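# The Index of Dirac Operators on Singular Projective Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the kernel and the index of the twisted Dolbeault–Dirac operators of a complex projective variety with arbitrary singularities, in the incomplete Fubini–Study metric and with coefficients in a variation of Hodge structure. The formula follows from a local theorem: every step of Saito's Hodge filtration on a pure Hodge module is given by square integrability. We prove this by deforming the metric to a complete one and comparing middle-degree harmonic forms on a ball.

*Key words:* index theorem; Dirac operators; singular varieties; $L^2$ cohomology; Hodge modules

## 1 Introduction

Cheeger's analysis of conic singularities [Ch] showed that square integrable sections over the regular part of a singular space can compute invariants of the whole space. Where the metric has a local model, this idea has led to index theorems. Albin and Gell-Redman [AG], for example, compute the index of the spin Dirac operator of an incomplete edge metric under a spectral condition on the link. The program of Cheeger, Goresky and MacPherson [CGM] concerns complex projective varieties with the metric induced from projective space. Such a metric is in general not of edge or iterated edge type. In this paper we prove an index theorem for the Dirac operators given by the complex structure of such a variety, with no condition on the singularities.

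Let $X\subset\mathbb P=\mathbb P^N$ be an irreducible variety of dimension $n$. Let $M\subset X_{\rm reg}$ be a nonempty Zariski open set with the Fubini–Study metric, and put $Z=X\setminus M$. Let $V=\bigoplus V^a$ be a polarized complex variation of Hodge structure on $M$, with its flat connection $D$ and its Hodge metric.

A form of bidegree $(b,c)$ with values in $V^a$ has *level* $a+b$, and $F^p$ denotes the forms whose components have level at least $p$. We have $D=D'+D''$, where $D''$ preserves the level and $D'$ raises it by one. For $V=\mathbb C$ the level is the holomorphic degree and $D''=\bar\partial$. A Hermitian holomorphic vector bundle $E$ on $X$ gives a Dirac operator
$$\eth_E=D''_E+D''^*_E$$
on forms with values in $V\otimes E$. We write $\eth^p_E$ for its restriction to level $p$.

For $U\subset X$ open, let $\mathcal L(U)$ consist of the $V$-valued forms $u$ on $U\cap M$ such that $u$ and $Du$ are square integrable on $K\cap M$ for every compact $K\subset U$. This is a filtered complex of fine sheaves on $X$. Put
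$$\mathcal W=\{u:\ u,\ Du,\ D^*u\in L^2\},$$
with derivatives taken as distributions on $M$. Let $\mathcal W(E)$ consist of the forms whose coefficients in local frames of $E$ are locally in $\mathcal W$.

**Theorem 1.1.** *For every $X$ and $V$ the following hold.*

1. *The minimal and maximal closed extensions of $D$ coincide.*
2. *$\mathcal L[n]$ is the intersection complex of $V$.*
3. *The operator $\eth_E$ with domain $\mathcal W(E)$ is self-adjoint and has compact resolvent.*

So $\eth^p_E$, as a map from forms of even degree to forms of odd degree, has an index. Theorem 1.1 does not determine it. Its first two parts are invariant under bi-Lipschitz maps, while the index depends on the complex structure along $Z$.

Assume now that $V$ comes from a polarized rational variation with quasi-unipotent local monodromy. Saito [Sa1, Sa2] extends $V$ to a pure Hodge module with strict support $X$, and every polarizable pure Hodge module on $\mathbb P$ is a direct sum of such extensions. Let $(\mathcal M,F_\bullet)$ be the underlying filtered right $\mathcal D_{\mathbb P}$-module, and set
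$$\mathcal I=\operatorname{DR}(\mathcal M)[-n],\qquad F^p\mathcal I=F_{-p}\operatorname{DR}(\mathcal M)[-n].$$
Each $\operatorname{Gr}^p_F\mathcal I$ is a complex of coherent $\mathcal O_X$-modules. With $\operatorname{td}_*$ the Baum–Fulton–MacPherson transformation [BFM], the unnormalized Hirzebruch class of [BSY] is
$$IT_y(X,V)=\sum_p(-y)^p\operatorname{td}_*[\operatorname{Gr}_F^p\mathcal I].$$

**Main Theorem.** *The complexes $(\mathcal L,F)$ and $(\mathcal I,F)$ are joined by filtered quasi-isomorphisms that are $\mathcal O_X$-linear on the graded pieces. For every $E$, $p$ and $q$, the kernel of $\eth_E^p$ on $q$-forms is is isomorphic to $\mathbb H^q(X,\operatorname{Gr}^p_F\mathcal I\otimes E)$, and*
$$\sum_p(-y)^p\operatorname{Ind}(\eth^p_E)=\int_X\operatorname{ch}(E)\cap IT_y(X,V).\tag{1.1}$$

The local result behind this describes the Hodge filtration without $V$-filtrations or resolutions. Let $z_1,\dots,z_N$ be affine coordinates, and let $u^{n,0}$ denote the part of $u$ of form bidegree $(n,0)$.

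**Theorem 1.2.** *A section $\sigma$ of $\mathcal M$, defined near $x\in X$ outside $Z$, extends to a germ of $F_k\mathcal M$ at $x$ if and only if near $x$*
$$\sigma=\sum_{\alpha\in\mathbb N^N}u_\alpha^{n,0}\cdot\partial^\alpha,$$
*where the $u_\alpha\in F^{|\alpha|-k}$ are square integrable $n$-forms satisfying*
$$Du_\alpha+\sum_i dz_i\wedge u_{\alpha-e_i}=0\quad\text{for all }\alpha .$$

The sum is finite because there are finitely many levels. For the smallest $k$, this is the known description of the lowest Hodge piece by square integrable holomorphic $n$-forms [SY, SZ].

**Corollary 1.3.** *The decomposition of $L^2$ harmonic forms by level is Saito's Hodge decomposition of $IH^*(X,V)$.*

The proofs go as follows. Mostowski's Lipschitz vector fields distort the Hodge metric by a bounded amount, which reduces Theorem 1.1 to a problem at one point. There we prove a weighted estimate in the critical degree $n-1$ by induction on the level.

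For the Main Theorem, we first observe that over a ball the differential operators of bounded order form a step of the Hodge filtration of an explicit variation. Hodge theory for the Bergman metric then shows that $\mathcal L\otimes\mathcal D$ is a filtered resolution of a single $\mathcal D$-module. To identify its filtration, we add $\varepsilon$ times a complete metric of Poincaré type. The $L^2$ spaces for $\varepsilon=0$ and $\varepsilon=1$ are not comparable. Nevertheless, a differential inequality in $\varepsilon$ shows that their closed $n$-forms define the same sections of $\mathcal M$ outside $Z$ (Proposition 5.1). At $\varepsilon=1$ we can compare with logarithmic forms on a resolution.

We now describe earlier work. For $V=\mathbb C$, Theorem 1.1(2) is the statement conjectured in [CGM]. Ohsawa [Oh] proved it for isolated singularities. He also stated the general case, but later accounts such as [PS2] record only the isolated one. Grieser and Lesch [GL] conjectured (1) for $V=\mathbb C$, and proved it for isolated singularities outside degrees $n-1$ and $n$. Its relation to the Kähler identities was studied by Brüning and Lesch [BL].

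The closest precedents for the Main Theorem are due to Pardon and Stern. They computed the $L^2$ Dolbeault cohomology in the extreme levels $p=0,n$ [PS1]. They also constructed the $L^2$ Hodge structure for isolated singularities, and proved a filtered comparison theorem for surfaces with isolated singularities [PS2]. For complete metrics on complements of normal crossing divisors, see [Zu1, CKS, KK, Moc]. We borrow the approximation by complete metrics from [De, Oh, PS1], and the estimate for potentials with bounded gradient from [DF, Gr].

## 2 Kähler identities and Dirac operator

### 2.1 Conventions

Smooth functions and Kähler forms on open subsets of $X$ are locally restrictions of ambient ones. Removing a proper subvariety from $M$ changes neither the minimal nor the maximal domain of $D$ or $D^*$, because a subvariety has zero capacity in a manifold. We therefore assume that $Z$ is cut out in $X$ by a hypersurface.

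Fix a projective resolution $\pi:\widetilde X\to X$ which is an isomorphism over $M$ and for which $Y=\widetilde X\setminus M$ has simple normal crossings. Fix a complete Kähler form $\widehat\omega$ on $M$ of Poincaré type along $Y$. By the distance-decreasing property of period maps, the Higgs field of $V$ is $\widehat\omega$-bounded [Sch]. Thus nonzero local flat sections $\sigma$ satisfy
$$\big|d\log|\sigma|\big|_{\widehat\omega}\le C.\tag{2.1}$$

For a Kähler form $\omega$, let $L=\omega\wedge$ and $\Lambda=L^*$. Let $\iota_a$ be the adjoint of $a\wedge$, and $\Pi^p$ the projection to level $p$. Put $D^c=i(D''-D')$ and $d^c=i(\bar\partial-\partial)$. Deligne's Kähler identities [Zu1, §2] say that on smooth forms
$$[\Lambda,D]=-D^{c*},\qquad[\Lambda,D^c]=D^*,\qquad\Delta=2\Delta'=2\Delta'',\tag{2.2}$$
and that $\Delta$ commutes with $\Pi^p$, $L$ and $\Lambda$. For a real function $\phi$ we have $[\Lambda,d^c\phi]=-\iota_{d\phi}$. For a $q$-form $v$ and a $(1,0)$-form $a$, pointwise,
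$$[\Lambda,\omega]v=(n-q)v,\qquad\langle[\Lambda,ia\wedge\bar a]v,v\rangle=|a|^2|v|^2-|\iota_av|^2-|\iota_{\bar a}v|^2.\tag{2.3}$$
We write $Q(v)=\|Dv\|^2+\|D^*v\|^2$.

### 2.2 The identities on an incomplete manifold

Consider any Kähler manifold with a variation for which $D_{\min}=D_{\max}$. Suppose there is a Kähler form $\widehat\omega$ such that $\omega_\varepsilon=\omega+\varepsilon\widehat\omega$ is complete for $\varepsilon>0$. Let $\Delta$ be the self-adjoint operator of the form $Q$ on $\mathcal W$, and put $R=(1+\Delta)^{-1}$. Everything in this subsection applies in particular to the metrics $\omega_\varepsilon$ themselves.

**Lemma 2.1.**

(a) *The operators $\Pi^p$, $L$ and $\Lambda$ commute with $R$ and preserve $\mathcal W$. On $\mathcal W$,*
$$Q(u)=\|D^cu\|^2+\|D^{c*}u\|^2=2\|D'u\|^2+2\|D'^*u\|^2=2\|D''u\|^2+2\|D''^*u\|^2.$$

(b) *Every $u\in F^p\mathcal W$ is an $L^2_{\rm loc}$ limit of forms $u_\varepsilon\in F^p$ with $\|u_\varepsilon\|_\varepsilon\to\|u\|$ and $\|Du_\varepsilon\|_\varepsilon\to\|Du\|$.*

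(c) *$\eth=D''+D''^*$ is self-adjoint on $\mathcal W$. The projection $\Pi^p$ identifies $\operatorname{Gr}^p_F\operatorname{Dom}D$ with the level $p$ part of the domain of the closure of $D''|_{\mathcal W}$.*

(d) *Let $D_p$ be the restriction of $D$ to $F^pL^2$. Then $\operatorname{Dom}D_p\cap\operatorname{Dom}D_p^*=F^p\mathcal W$, and on this space $Q(u)\le2\|Du\|^2+2\|D_p^*u\|^2$.*

*Proof.* For $f\in C_c^\infty$ put $u_\varepsilon=(1+\Delta_\varepsilon)^{-1}f$. The $\omega_\varepsilon$-norms of $u_\varepsilon$, $Du_\varepsilon$, $D^*u_\varepsilon$, $DD^*u_\varepsilon$ and $D^*Du_\varepsilon$ are bounded. By interior estimates and Fatou's lemma, a subsequence converges smoothly to a solution of $(1+\Delta)u=f$ for which the same five forms are in $L^2(\omega)$. Since $D_{\min}=D_{\max}$, this forces $u=Rf$.

By completeness, $(1+\Delta_\varepsilon)^{-1}$ commutes with $\Pi^p$ and $L_\varepsilon$. Passing to the limit gives the commutation in (a). Hence all the operators in (2.2) preserve $\mathcal W^\infty=\bigcap_j\operatorname{Dom}\Delta^j$, and their formal adjoints are true adjoints there. This space is dense in $\mathcal W$, so (a) follows from (2.2).

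Next,
$$\|u_\varepsilon\|^2_\varepsilon+Q_\varepsilon(u_\varepsilon)=\langle f,u_\varepsilon\rangle_\varepsilon\longrightarrow\|u\|^2+Q(u).$$
Each of the three terms on the left is lower semicontinuous, so each converges. This proves (b) on the dense subspace $R(F^pC_c^\infty)$. A diagonal argument gives the general case.

The symmetric operator $\eth$ has square $\Delta/2$, so $\eth\pm i$ is bijective on $\mathcal W^\infty$. Its closure is therefore self-adjoint, with domain $\mathcal W$. If $u\in F^p\operatorname{Dom}D$, then $D''e^{-r\Delta}\Pi^pu=e^{-r\Delta}\Pi^pDu$ converges as $r\to0$. So $\Pi^pu$ is in the domain of the closure of $D''$. Conversely, a level $p$ element $u$ of that domain equals $a+D''b$, where
$$a=Ru+2D''^*RD''u,\qquad b=2D''^*Ru$$
lie in $\Pi^p\mathcal W$. Then $a+Db\in F^p\operatorname{Dom}D$ lifts $u$. This proves (c).

For $u\in F^p\mathcal W$ we have the orthogonal decomposition $D^*u=D_p^*u+D'^*\Pi^pu$. By (a), $\|D'^*\Pi^pu\|^2\le Q(u)/2$, which gives the inequality in (d). The operators $e^{-r\Delta}$ commute with $D_p$, hence with $D_p^*$. Applying the inequality to $e^{-r\Delta}u$ gives the statement about domains. ∎

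**Lemma 2.2.** *If $\phi$ is real and smooth with $d\phi$ and $dd^c\phi$ bounded, then for $v\in\mathcal W$*
$$\langle[\Lambda,dd^c\phi]v,v\rangle=-\langle Dv,d\phi\wedge v\rangle-\langle\iota_{d\phi}v,D^*v\rangle-\langle d^c\phi\wedge v,D^cv\rangle-\langle D^{c*}v,\iota_{d^c\phi}v\rangle.\tag{2.4}$$
*In particular*
$$|\langle[\Lambda,dd^c\phi]v,v\rangle|\le2\big\||d\phi|v\big\|\,Q(v)^{1/2}.\tag{2.5}$$

*Proof.* Let $\eta$ be exterior multiplication by $d^c\phi$. It preserves $\operatorname{Dom}D$, and $dd^c\phi=D\eta+\eta D$. Since $Lv,\Lambda v\in\mathcal W$, the left side of (2.4) equals
$$\langle\eta v,D^*Lv\rangle+\langle\Lambda\eta Dv,v\rangle-\langle\eta\Lambda v,D^*v\rangle-\langle\eta D\Lambda v,v\rangle.$$
Substitute $D^*L=LD^*-D^c$, $D\Lambda=\Lambda D+D^{c*}$ and $[\Lambda,\eta]=-\iota_{d\phi}$. Then (2.5) follows from Cauchy–Schwarz and Lemma 2.1(a). ∎

### 2.3 Localization

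Let $\mathcal W_c(U)$ denote the forms in $\mathcal W$ with compact support in an open set $U\subset X$. The support may meet $Z$. We consider three local properties.

- **(S)** Every compactly supported section of $\mathcal L$ on $U$ is a graph norm limit of forms in $C_c^\infty(U\cap M)$.
- **(I)** $\mathcal L[n]|_U$ is the intersection complex: it is perverse, with no nonzero subobject or quotient supported on $Z$.
- **(R)** Bounded sequences in $\mathcal W_c(U)$ with supports in a fixed compact set have $L^2$-convergent subsequences.

If (S) holds on $U$, then for any Kähler form on $U$ the operators $\Pi^p,L,\Lambda$ preserve $\mathcal W_c(U)$. On this space $Q(Lu,v)=Q(u,\Lambda v)$, and the identities of Lemmas 2.1(a) and 2.2 hold.

To see this, polarize and use a partition of unity to reduce to forms supported in one small ball. Adding $i\partial\bar\partial\chi(|z|^2)$, for a suitable convex increasing $\chi$, makes the metric complete towards the boundary of the ball without changing it on the supports. Cutoffs and (S) then give $D_{\min}=D_{\max}$, so Section 2.2 applies.

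We rescale any affine ball $B$ to the unit ball and use the Bergman metric
$$\rho=-\log(1-|z|^2),\qquad\omega_B=i\partial\bar\partial\rho,\qquad|\partial\rho|^2\le|z|^2\le\min(1,\rho).\tag{2.6}$$
If (S) holds on $X\cap B$, then Section 2.2 applies to $(M\cap B,\omega_B)$. Taking $\phi=\rho$ in (2.5) gives the Donnelly–Fefferman–Gromov estimate
$$\|v\|^2\le CQ(v)\quad\text{for }v\in\mathcal W\text{ of degree}\ne n.\tag{2.7}$$

## 3 Mapping properties of $\eth$

We prove (S), (I) and (R) for all $X$ and $V$ by induction on $n$. The case $n=0$ is trivial, and a reducible variety is treated one component at a time.

### 3.1 Reduction to a point

We use the following consequence of Mostowski's theorem on Lipschitz stratifications [Mos]; see also [Pa]. *A complex analytic germ $H\subset\mathbb C^N$ has a stratification by complex manifolds such that every tangent vector to a stratum extends locally to a Lipschitz vector field on $\mathbb C^N$ tangent to all the strata.* We also use the following claim, which is proved in the appendix.

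**Claim 3.1.** *Let $f$ be an irreducible polynomial, and let $\xi:\mathbb C^N\to\mathbb C^N$ be Lipschitz with $df(\xi)=0$ on $\{f=0\}$. Then $|df(\xi)|\le C|f|$.*

**Lemma 3.2.** *Properties (S), (I) and (R) hold on a punctured neighborhood of each point of $X$.*

*Proof.* Work in an affine chart. Cover $\widetilde X$ by finitely many compact patches with rational coordinate functions $y_j$ adapted to $Y$. On each patch, $|\xi|_{\widehat\omega}\le C\sum_j|dy_j(\xi)/y_j|$. Write the $y_j$ as quotients of polynomials. Let $f_1,\dots,f_r$ be the irreducible factors of these polynomials and of defining equations for $X$ and $Z$. Apply Mostowski's theorem to $H=\{f_1\cdots f_r=0\}$.

Let $x\in X$ be a nearby point other than a zero-dimensional stratum. There are Lipschitz fields $\xi_1,\xi_2$ near $x$, tangent to $H$, with $\xi_2(x)=i\xi_1(x)\ne0$. Choose a complex linear function $\ell$ with $\ell(\xi_1(x))=1$. After taking linear combinations with real Lipschitz coefficients, we have $\ell(\xi_1)=1$ and $\ell(\xi_2)=i$ near $x$. Then
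$$h(r_1,r_2,z)=\exp(r_1\xi_1)\exp(r_2\xi_2)z,\qquad\ell(z)=\ell(x),$$
is a local bi-Lipschitz homeomorphism. Its inverse is obtained by flowing backwards.

Apply Claim 3.1 to cutoffs of the $\xi_j$. By Gronwall's inequality the flows preserve $X$ and $M$. The claim also shows that $|\xi_j|_{\widehat\omega}$ is bounded. By (2.1), parallel transport along the flows changes the Hodge norm by a bounded factor.

Thus near $x$, up to uniform equivalence of metrics, $(X,M,V)$ is the product of a square with a slice $(X',M',V')$. Since $\ell|_M$ is a submersion there, $M'$ is smooth of dimension $n-1$, and it is dense in $X'$. The inductive hypothesis applies to the slice.

On the product, expand a compactly supported form in a Fourier series in $(r_1,r_2)$. The partial sums converge in graph norm, and the coefficients $u_\nu$ lie in the complex of the slice. This proves (S). The identity $Q(u)=\sum_\nu(|\nu|^2\|u_\nu\|^2+Q(u_\nu))$ then proves (R). The homotopy operator of the Poincaré lemma in $r_j$, averaged over the initial point, preserves local square integrability. So the complex on the product is quasi-isomorphic to the pullback of that on the slice, which proves (I).

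Pullback by $h$ preserves (S). It preserves (I) by the topological invariance of the intersection complex [GM].

It remains to see that, given (S), property (R) passes to a uniformly equivalent measurable metric. Let $u_j$ be weakly null in $\mathcal W$ for the second metric, with fixed compact support. Use the Laplacian of $D_{\min}$ for the first metric to write
$$u_j=a_j+Db_j,\qquad a_j=Ru_j+D^*RDu_j,\quad b_j=D^*Ru_j.$$
By (R) for the first metric, $a_j,b_j\to0$ in $L^2$ on compact sets. In the second metric, $\|u_j\|^2=\langle a_j,u_j\rangle+\langle b_j,D^*u_j\rangle\to0$. ∎

### 3.2 A weighted estimate

Assume (S) on $U$. Let $\omega=i\partial\bar\partial\tau$ be a Kähler form on $U$ with $\tau>0$ and
$$t:=|\partial\tau|^2/\tau\le1+\kappa,\qquad\kappa\ge0.$$
Let $0<s\le1$ and $\phi=s\log\tau$. Following the formalism of [Si], put $D_\phi=D-d\phi\wedge$ and $\widetilde D=D^c+d^c\phi\wedge$. For a form $v$ set
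$$\mathcal E^2=\|D_\phi v\|^2+\|D_\phi^*v\|^2,\quad\widetilde{\mathcal E}^2=\|\widetilde Dv\|^2+\|\widetilde D^*v\|^2,\quad J^2=\|\iota_{\partial\phi}v\|^2+\|\iota_{\bar\partial\phi}v\|^2.$$

**Proposition 3.3.** *There is a constant $C$, depending only on $n$ and the range of levels, such that every $v\in\mathcal W_c(U)$ of degree $q\le n-1$ satisfies*
$$\widetilde{\mathcal E}^2+4s^{-1}J^2\le\mathcal E^2+4s\kappa\|\tau^{-1/2}v\|^2,\tag{3.1}$$
$$s\|\tau^{-1/2}v\|\le C\mathcal E\qquad\text{if }\kappa\le s/C.\tag{3.2}$$

*Proof.* Expanding the squares and using (2.4) gives $\mathcal E^2-\widetilde{\mathcal E}^2=2\langle[\Lambda,dd^c\phi]v,v\rangle$. We have $i\partial\bar\partial\phi=s\omega/\tau-s^{-1}i\partial\phi\wedge\bar\partial\phi$. So (2.3) yields
$$\mathcal E^2=\widetilde{\mathcal E}^2+4s^{-1}J^2+4s\int(n-q-t)\frac{|v|^2}\tau.\tag{3.3}$$
This proves (3.1).

When $q=n-1$, the last term degenerates where $t=1$. To control $v$ there, put $v^p=\Pi^pv$ and note that
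$$\tfrac12(D_\phi-i\widetilde D)=D''-\partial\phi\wedge,\qquad\tfrac12(D_\phi+i\widetilde D)=D'-\bar\partial\phi\wedge.$$
Taking components, each of the forms
$$D''v^p-\partial\phi\wedge v^{p-1},\qquad D''^*v^p-\iota_{\partial\phi}v^{p+1},\qquad D'v^p-\bar\partial\phi\wedge v^{p+1}$$
has norm at most $\mathcal E+\widetilde{\mathcal E}$. Lemma 2.1(a) gives $\|D'v^p\|\le\|D''v^p\|+\|D''^*v^p\|$. Also $|\partial\phi|^2|w|^2=|\bar\partial\phi\wedge w|^2+|\iota_{\bar\partial\phi}w|^2$ for any form $w$. Hence
$$\big\||\partial\phi|v^{p+1}\big\|\le\big\||\partial\phi|v^{p-1}\big\|+2J+3(\mathcal E+\widetilde{\mathcal E}).$$
Induction on $p$, starting below the lowest level, gives
$$s^2\int t\,\frac{|v|^2}\tau\le C(\mathcal E^2+\widetilde{\mathcal E}^2+J^2).$$
Add the nonnegative quantity $s^2\int(1+\kappa-t)|v|^2/\tau$ to the left side and use (3.3). We obtain
$$s^2\|\tau^{-1/2}v\|^2\le C\mathcal E^2+Cs\kappa\|\tau^{-1/2}v\|^2,$$
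and (3.2) follows after enlarging $C$. ∎

If $\tau:U\to(0,\infty)$ is proper, we use cutoffs $\chi_j=\chi(j^{-1}\log\tau)$, where $\chi\in C_c^\infty(\mathbb R)$ equals $1$ near $0$. They satisfy $|d\chi_j|\le C/(j\sqrt\tau)$. So (3.1) and (3.2) extend to all $v$ with $\tau^{-1/2}v$, $Dv$, $D^*v\in L^2$.

### 3.3 The domain at a point

For the rest of Section 3, $B$ is a small ball about a point of $Z$, and $B^*=B\setminus\{0\}$. We use the same letters for their intersections with $X$, and we use the metric $\omega_B$. By Lemma 3.2, the three properties hold on $B^*$ for both $V$ and $V^*$.

**Lemma 3.4.** *Property (S) holds on $B$.*

*Proof.* By the Hodge star, the equality $D_{\min}=D_{\max}$ in degree $q$ for $V$ is equivalent to that in degree $2n-1-q$ for $V^*$. So let $q\le n-1$. Let $u\in\operatorname{Dom}D_{\max}$ be a $q$-form that is graph orthogonal to $\operatorname{Dom}D_{\min}$. We must show that $u=0$.

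We have $D^*Du=-u$, hence $D^*u=0$. By Section 2.3, both $w=u$ and $w=\Lambda u$ satisfy
$$Q(w,\xi)+\langle w,\xi\rangle=0\quad\text{for all }\xi\in\mathcal W_c(B^*).$$

First, such an $L^2$ solution vanishes if its degree is at most $n-2$. In these degrees, (2.5) with $\phi=\log\rho$ gives the Hardy inequality $Q(v)\ge\frac12\|\rho^{-1/2}v\|^2$ on $\mathcal W_c(B^*)$. Put $\psi=\chi_j\min(1,\sqrt\rho)$, so that $|d\psi|\le\psi/\sqrt{2\rho}+C/j$. Testing with $\xi=\psi^2w$ gives
$$Q(\psi w)+\|\psi w\|^2=\big\||d\psi|w\big\|^2\le\tfrac12\|\rho^{-1/2}\psi w\|^2+O(1/j).$$
Hence $w=0$. We may therefore assume that $q=n-1$ and $\Lambda u=0$.

Next, let $w\in\mathcal W_c(B^*)$ have degree $n-1$, with $\Lambda w=0$. We claim that, uniformly for $0<s\le1/2$,
$$s\|\rho^{s-1/2}w\|\le CA,\qquad A=\|\rho^sDw\|+\|\rho^sD^*w\|.\tag{3.4}$$
Apply Proposition 3.3 with $\tau=\rho$, $\kappa=0$ and $v=\rho^sw$. Then
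$$D_\phi v=\rho^sDw,\qquad D_\phi^*v=\rho^sD^*w-2\iota_{d\phi}v.$$
Since $\|2\iota_{d\phi}v\|^2\le8J^2\le4s^{-1}J^2$, we get
$$\mathcal E^2\le A^2+4s^{-1}J^2+2A\|D_\phi^*v\|.$$
On the other hand $[\Lambda,\widetilde D]=D_\phi^*$ and $\Lambda v=0$, so $\|D_\phi^*v\|\le C\widetilde{\mathcal E}$. Now (3.1) gives $\widetilde{\mathcal E}^2\le A^2+CA\widetilde{\mathcal E}$. Thus $\widetilde{\mathcal E}\le CA$, then $\mathcal E\le CA$, and (3.2) proves (3.4).

Let $u_0=\chi u$, where $\chi=1$ near $0$ and $\chi$ is supported in $\{\rho<1\}$. Cutoffs show that $u-u_0\in\operatorname{Dom}D_{\min}$.

Fix a small $c>0$. Suppose that $\rho^{s'-1/2}u_0\in L^2$ for some $s'\in(0,1/2]$, as is true for $s'=1/2$. Put $s=s'/(1+c)$ and $\psi=\min(1,(\rho/\delta)^{cs})$. The cutoffs $\chi_j$ allow us to apply (3.4) to $\psi u_0$. Since $|d\psi|\le\sqrt2\,cs\,\psi/\sqrt\rho$, the terms containing $d\psi$ can be absorbed, with $c$ independent of $s$. Letting $\delta\to0$ gives
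$$s\|\rho^{s-1/2}u_0\|\le C(\|Du_0\|+\|D^*u_0\|).$$
By iteration this holds along a sequence $s\to0$. The forms $\rho^su_0$ then lie in $\operatorname{Dom}D_{\min}$, are bounded in graph norm, and converge to $u_0$ in $L^2$. So $u\in\operatorname{Dom}D_{\min}$, and $u=0$. ∎

### 3.4 Local cohomology

The ball $B$ is small and (I) holds on $B^*$. By the local conic structure of $X$, the cohomology of $\mathcal L(B^*)$ is finite dimensional and restricts isomorphically to each shell $\{r<|z|<1\}$. In particular, the exact forms are closed in the Fréchet space of locally $L^2$ forms. The Hahn–Banach theorem gives:

$(*)$ *A closed form in $\mathcal L(B^*)$ is exact if it annihilates all closed $V^*$-valued $L^2$ forms with compact support in $B^*$.*

**Lemma 3.5.** *Let $u\in\mathcal L(B^*)$ have degree $q\le n-1$, with $Du$ square integrable near $0$. Then $u-Dw\in\mathcal L(B)$ for some $w\in\mathcal L(B^*)$ that vanishes near $\partial B$.*

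*Proof.* We may assume that $u$ vanishes near $\partial B$, and we may cut off $w$ at the end. Choose a large integer $l\ge2n$. Put
$$\gamma=\frac{n-q}{n-q+1},\qquad h=\rho^{\gamma/l},\qquad\tau_a=(h-a)^l\ \text{ on }U_a=\{h>a\},\quad a\ge0.$$
By (2.6), $h$ is strictly plurisubharmonic on $B^*$. So $\tau_a$ is proper and satisfies the hypotheses of Section 3.2 with $\kappa=1/(l-1)$. Using the metric $i\partial\bar\partial\tau_a$, define a norm on $j$-forms by $\|v\|_a^2=\int|v|^2\tau_a^{j-q+1}$.

This is the $L^2$ norm with weight $\tau_a^{n-q+1}$ for the metric
$$g_a=\frac{i\partial\bar\partial\tau_a}{\tau_a}=l\,\frac{i\partial\bar\partial h}{h-a}+l(l-1)\frac{i\partial h\wedge\bar\partial h}{(h-a)^2}.$$
Since $g_0\le g_a\le(h/(h-a))^2g_0$ and $l\ge2n$, we have $\|\cdot\|_a\le\|\cdot\|_0$ on $U_a$. Also $\gamma^2\omega_B/\rho\le g_0\le\gamma\omega_B/\rho$. So $\|v\|_0$ is equivalent to $\|v\|$ in degree $q$, and to $\|\rho^{1/2}v\|$ in degree $q+1$. It follows that $\|u\|_a<\infty$ for $a>0$, and that $\|Du\|_a$ is bounded as $a\to0$.

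Let $u_a$ be the $\|\cdot\|_a$-orthogonal projection of $u|_{U_a}$ to the complement of $DC_c^\infty(U_a\cap M)$. Then $v=\tau_au_a$ satisfies $D^*v=0$ in the metric $i\partial\bar\partial\tau_a$. Proposition 3.3 with $s=1$ gives
$$\mathcal E^2\le\|Du\|_a^2+2J^2\le\|Du\|_a^2+(\tfrac12+C\kappa)\mathcal E^2.$$
For large $l$ we conclude that $\|u_a\|_a\le C\mathcal E\le C'\|Du\|_a$. A weak local limit $u'$ of the $u_a$ is square integrable and satisfies $Du'=Du$. By $(*)$, $u-u'$ is exact. ∎

**Lemma 3.6.** *Property (I) holds on $B$, and $H^n(\mathcal L(B))=0$.*

*Proof.* By Lemma 3.5, the map $H^q(\mathcal L(B))\to H^q(\mathcal L(B^*))$ is bijective for $q<n$ and injective for $q=n$.

Let $\beta$ be a closed $V^*$-valued $L^2$ form of degree $n$ with compact support in $B^*$. Since restriction to an outer shell is an isomorphism on cohomology, $\beta=Dv$ on $B^*$ with $v$ vanishing near $\partial B$. By Lemma 3.5 we can take $v$ square integrable. Then (S) shows that $\beta$ annihilates every closed form in $\mathcal L^n(B)$. By $(*)$ and injectivity, $H^n(\mathcal L(B))=0$.

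Put $\delta=1-|z|^2$. Relative to the Euclidean metric on $M$, the form $\omega_B$ has $n-1$ eigenvalues $\delta^{-1}$ and one in $[\delta^{-1},\delta^{-2}]$. So the $L^2$ density of a $q$-form is multiplied by at most $\delta^{q-n-1}$. For $q>n$, a closed section of $\mathcal L$ near $\overline B$ is therefore in $L^2(\omega_B)$, and it is exact on $B$ by (2.7).

These statements hold for all small $B$. Hence $\mathcal L\simeq\tau_{\le n-1}Rj_*j^*\mathcal L$ for $j:B^*\to B$. This is Deligne's formula for the intersection complex [GM]. ∎

### 3.5 Compactness and proof of Theorem 1.1

To complete the induction we prove (R) on $B$. For $\phi=(\rho+\delta)^{1/2}$ with a constant $\delta>0$, the form $d\phi$ is bounded uniformly in $\delta$, and
$$dd^c\phi=\phi^{-1}\Big(\omega_B-\frac{i\partial\rho\wedge\bar\partial\rho}{2(\rho+\delta)}\Big).$$
By (2.3), (2.5) and (2.6), $\int\rho^{-1/2}|v|^2\le C\|v\|Q(v)^{1/2}$ in degrees other than $n$. Together with (R) on $B^*$, this proves (R) on $B$ in those degrees.

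Let $u_j$ be $n$-forms, weakly null in $\mathcal W$, with supports in a compact set $K$. By (2.7), we can write $u_j=h_j+Da_j+D^*b_j$, with $h_j$ harmonic and with $a_j,b_j$ weakly null in $\mathcal W$.

By Lemma 3.6 and the open mapping theorem, $h_j=Dc_j$ near $K$, where $c_j$ depends linearly and boundedly on $h_j$. After cutting off $c_j$ and projecting to $(\ker D)^\perp$, it too is weakly null in $\mathcal W$. The forms $a_j,b_j,c_j$ have degree $n\pm1$, so they tend to zero in $L^2(K)$. Therefore
$$\|u_j\|^2=\langle a_j+c_j,D^*u_j\rangle+\langle b_j,Du_j\rangle\to0.$$

*Proof of Theorem 1.1.* Parts (1) and (2) are (S) and (I). For (3), embed $E$ smoothly and isometrically in a trivial bundle, with orthogonal projection $\varpi$. The commutator $[\eth,\varpi]$ is bounded, so by Lemma 2.1(c) the operator $\varpi\eth\varpi$ is self-adjoint on $\mathcal W(E)$. It differs from $\eth_E$ by a bounded symmetric endomorphism. Compactness of the resolvent follows from (R). ∎

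The same embedding and Lemma 2.1(c) show that $\Gamma(X,\operatorname{Gr}_F^p\mathcal L\otimes E)$ is the domain of a Hilbert complex with differential $D''_E$. The self-adjoint Dirac operator of that complex extends $\eth^p_E$, so it equals $\eth^p_E$. Consequently
$$\ker\eth_E^p\cap\{q\text{-forms}\}\cong\mathbb H^q(X,\operatorname{Gr}_F^p\mathcal L\otimes E),\tag{3.5}$$
and these spaces are finite dimensional.

## 4 Differential operators and harmonic forms on the ball

From now on $V$ is as in the Main Theorem. We regard $\mathcal L$ as a complex on $\mathbb P$, and write $\mathcal O$ and $\mathcal D$ for the analytic sheaves on $\mathbb P$.

### 4.1 The induced complex

Define a filtered complex of right $\mathcal D$-modules by
$$\mathcal N=\mathcal L\otimes_{\mathcal O}\mathcal D,\qquad F_k\mathcal N=\sum_jF^{j-k}\mathcal L\otimes F_j\mathcal D,$$
$$D(u\otimes P)=Du\otimes P+\sum_idz_i\wedge u\otimes\partial_iP.$$
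The Spencer resolution gives a filtered quasi-isomorphism
$$\operatorname{DR}(\mathcal N)\longrightarrow\mathcal L,\qquad u\otimes P\mapsto P(1)u.\tag{4.1}$$
On graded pieces it is a Koszul resolution; see [Sa1, §2.2].

Over $M$, Lemma 2.1(c) and mollification identify $\operatorname{Gr}_F\mathcal L$ with the ordinary local $L^2$ complex of $D''$. Hence $\Omega_M^\bullet\otimes V\to\mathcal L|_M$ is a filtered quasi-isomorphism. It follows that $\mathcal H^n(\mathcal N)=\mathcal M$ outside $Z$.

Explicitly, the class of a cocycle of degree $n$ is
$$\Phi\Big(\sum u_\alpha\otimes\partial^\alpha\Big)=\sum u_\alpha^{n,0}\cdot\partial^\alpha.$$
This is computed in the Dolbeault resolution of $\mathcal M$ by currents on $M$. In coordinates adapted to $M\subset\mathbb P$, tangential derivatives act by minus the flat Lie derivative, and normal derivatives are free variables. Thus on $F_k\mathcal N^n$ the map $\Phi$ is a differential operator on $M$, and it vanishes on exact elements.

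### 4.2 A variation on the ball

Give $\mathbb C^{1+N}$ the Hermitian form $|w_0|^2-\sum_{i\ge1}|w_i|^2$, and put $e(z)=(1,z)$. The decomposition $\mathbb Ce\oplus e^\perp$ defines a polarized complex variation on $B$. Let $S_m$ be its $m$th symmetric power, indexed so that
$$F^{-j}S_m=e^{m-j}\operatorname{Sym}^j\mathbb C^{1+N}.$$
These are the homogeneous variations of Eichler–Shimura theory; compare [Zu2].

The map $P\mapsto P(e^m)$ is left $\mathcal D$-linear. It identifies $F_j\mathcal D$ with $F^{-j}S_m$ for $j\le m$. Let $p_0$ be the largest level of a $V$-valued form. Only orders $j\le k+p_0$ occur in $F_k\mathcal N$, so on $B$
$$F_k\mathcal N\cong F^{-k}\mathcal L(V\otimes S_m)\qquad\text{for }m\ge k+p_0.\tag{4.2}$$
The flat bundle $S_m$ is trivial and has a smooth metric. So (S) holds for $V\otimes S_m$ on $X\cap B$.

With $\delta=1-|z|^2$, the Hodge norms satisfy $|e|^2=\delta$ and $|\partial_ie|^2\le C/\delta$. Therefore
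$$|\partial^\alpha e^m|^2\le C\delta^{m-2|\alpha|}.\tag{4.3}$$
Adding $\omega_B$ to a metric that dominates a multiple of the Euclidean one multiplies $L^2$ densities by at most $C\delta^{-2n}$. We always take $m\ge2(k+p_0)+2n$. Then every section of $F_k\mathcal N$ near $\overline B$ becomes, under (4.2), a square integrable form on $(M\cap B,\omega_B)$.

**Proposition 4.1.** *We have $\mathcal H^q(F_k\mathcal N)=0$ for $q\ne n$, and $\mathcal H^n(F_k\mathcal N)\to\mathcal H^n(F_{k+1}\mathcal N)$ is injective.*

*Proof.* Represent a germ of a cocycle near a closed ball, and use (4.2). By (2.7) and Lemma 2.1(d), the Hilbert complex $F^{-k}\operatorname{Dom}D$ on the ball is exact in degrees other than $n$. This gives the first assertion.

The same estimates show that in degree $n$ this complex has closed range, and that its harmonic elements are harmonic for the full complex. Let $u\in F_k\mathcal N^n$ be a cocycle that is exact in $F_{k+1}\mathcal N$, and choose $m$ large enough for $k+1$. Then $u$ is orthogonal to all harmonic forms. It is therefore exact in $F^{-k}\operatorname{Dom}D$. ∎

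Thus $\mathcal M'=\mathcal H^n(\mathcal N)$ is a $\mathcal D$-module filtered by $F_k\mathcal M'=\mathcal H^n(F_k\mathcal N)$, and
$$\mathcal N\longleftarrow\tau_{\le n}\mathcal N\longrightarrow\mathcal M'[-n]\tag{4.4}$$
are filtered quasi-isomorphisms.

## 5 Equivalence of filtrations

### 5.1 Deformation to a complete metric

Fix $B$, $k$ and $m$ as above, and put $p=-k$. On $M\cap B$ let $\omega_\varepsilon=\omega_B+\varepsilon\widehat\omega$ for $0\le\varepsilon\le1$. Let $G_\varepsilon$ be the space of $n$-forms $w\in F^p$ with values in $V\otimes S_m$ such that $w,Dw\in L^2(\omega_\varepsilon)$. Let $\mathcal Z_\varepsilon\subset G_\varepsilon$ be the closed forms. For $\varepsilon>0$ these spaces do not depend on $\varepsilon$, although their norms do.

**Proposition 5.1.** $\Phi(\mathcal Z_0)=\Phi(\mathcal Z_1)$.

*Proof.* Diagonalizing $\widehat\omega$ with respect to $\omega_\varepsilon$ shows that, for a fixed $q$-form $w$,
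$$\varepsilon\partial_\varepsilon\|w\|_\varepsilon^2=\langle[\Lambda_\varepsilon,\varepsilon\widehat\omega]w,w\rangle_\varepsilon=(n-q)\|w\|_\varepsilon^2-\langle[\Lambda_\varepsilon,\omega_B]w,w\rangle_\varepsilon.$$
Now $\omega_B=\frac12dd^c\rho$ and $|d\rho|_\varepsilon\le\sqrt2$. If $w$ lies in the space $\mathcal W$ of $\omega_\varepsilon$, then (2.5) gives
$$\Big|\varepsilon\partial_\varepsilon\|w\|^2_\varepsilon-(n-q)\|w\|^2_\varepsilon\Big|\le\sqrt2\,\|w\|_\varepsilon Q_\varepsilon(w)^{1/2}.\tag{5.1}$$

We will differentiate extremal values of quadratic functionals with respect to $\varepsilon>0$. These values are locally Lipschitz. At a point of differentiability, the derivative is obtained by holding the extremizer fixed.

*From $\mathcal Z_1$ to $\mathcal Z_0$.* Let $u\in\mathcal Z_1$. Let $u_\varepsilon$ have least $\varepsilon$-norm in $u+\overline{\operatorname{im}D_p}$. By Lemma 2.1(d), $Q_\varepsilon(u_\varepsilon)=0$. So (5.1) shows that $\|u_\varepsilon\|_\varepsilon$ is constant. A weak local limit as $\varepsilon\to0$ lies in $\mathcal Z_0$, and it has the same image under $\Phi$ as $u$.

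*From $\mathcal Z_0$ to $\mathcal Z_1$.* Let $\Gamma$ be the space of functionals obtained by pairing $\Phi(w)$ with a smooth test section compactly supported in $M\cap B$. Fix $\gamma\in\Gamma$. It vanishes on $\operatorname{im}D_p$, and $|\gamma(w)|\le C\|w\|_\varepsilon$ uniformly in $\varepsilon$. The constants below may depend on $\gamma$.

For $T>0$ and $\varepsilon>0$ define
$$\mu(\varepsilon,T)=\max_{w\in G_\varepsilon}\big\{2\operatorname{Re}\gamma(w)-\|w\|_\varepsilon^2-T\|Dw\|_\varepsilon^2\big\}.$$
The maximizer $w$ satisfies
$$\gamma(v)=\langle v,w\rangle_\varepsilon+T\langle Dv,Dw\rangle_\varepsilon\quad\text{for all }v\in G_\varepsilon.$$
Taking $v=w$ gives $\|w\|_\varepsilon\le C$ and $\|Dw\|_\varepsilon\le CT^{-1/2}$. Taking $v$ exact gives $D_p^*w=0$. Taking $v$ arbitrary gives $Dw\in\operatorname{Dom}D_p^*$, with $\|D_p^*Dw\|_\varepsilon\le C/T$. By Lemma 2.1(d),
$$Q_\varepsilon(w)\le C/T,\qquad Q_\varepsilon(Dw)\le C/T^2.$$

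Now vary $\varepsilon$ with $T/\varepsilon$ held fixed, and apply (5.1) to $w$ and to $Dw$. The form $Dw$ has degree $n+1$, so its main term cancels the derivative of $T$. What remains is
$$\Big|\varepsilon\frac{d\mu}{d\varepsilon}\Big|\le CT^{-1/2}.$$
Integrating from $\varepsilon$ to $1$ along this path yields
$$|\mu(\varepsilon,T)-\mu(1,T/\varepsilon)|\le C\int_\varepsilon^1(Tr/\varepsilon)^{-1/2}\frac{dr}r\le2CT^{-1/2}.\tag{5.2}$$

Write $\|\gamma\|_{\mathcal Z_1}$ for the norm of the restriction of $\gamma$ to $\mathcal Z_1$. As $T'\to\infty$, weak limits of the maximizers for $\mu(1,T')$ are closed. Hence $\limsup\mu(1,T')\le\|\gamma\|^2_{\mathcal Z_1}$.

Let $u\in\mathcal Z_0$. Projecting to $(\operatorname{im}D_p)^\perp$ does not change $\Phi(u)$, so by Lemma 2.1(d) we may assume $u\in F^p\mathcal W$. Insert the forms $u_\varepsilon$ of Lemma 2.1(b) in the definition of $\mu$ and use (5.2). Letting first $\varepsilon\to0$ and then $T\to\infty$ gives
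$$2\operatorname{Re}\gamma(u)-\|u\|^2_0\le\|\gamma\|^2_{\mathcal Z_1}.$$
Rescaling $u$, we get $|\gamma(u)|\le\|u\|_0\|\gamma\|_{\mathcal Z_1}$ for every $\gamma\in\Gamma$. By Hahn–Banach there is $u'\in\mathcal Z_1$ with $\gamma(u')=\gamma(u)$ for all $\gamma$. That is, $\Phi(u')=\Phi(u)$. ∎

### 5.2 Logarithmic forms

Let $V_*$ and $V_!$ be Deligne's extensions of $V$ to $\widetilde X$, with residue eigenvalues in $[0,1)$ and $(0,1]$ respectively. The Hodge filtration extends to both by subbundles [Sch]. Let $\mathcal M_*$ and $\mathcal M_!$ be the filtered $\mathcal D$-modules underlying the $*$ and $!$ direct images of $V$ under the affine map $M\to\mathbb P$.

We use the following results of Saito; see [Sa2, §§2, 4 and Proposition 3.11] and [Sa1, §2.3].

- For $?\in\{*,!\}$,
$$F_k\mathcal M_?=R^n\pi_*F_k\big(\Omega^\bullet_{\widetilde X}(\log Y)\otimes V_?\otimes\pi^*\mathcal D\big),\tag{5.3}$$
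with differential and filtration defined as for $\mathcal N$.
- The natural maps $\mathcal M_!\to\mathcal M\to\mathcal M_*$ are respectively surjective and injective, and both are strict for $F$.
- $\mathcal M_*$ is the localization of $\mathcal M$ along the hypersurface cutting out $Z$. In particular, its sections are determined by their restrictions outside $Z$.

**Proposition 5.2.** *The map $\Phi$ defines a morphism $\mathcal M'\to\mathcal M_*$, and*
$$F_k\mathcal M\subset\Phi(F_k\mathcal M')\subset F_k\mathcal M_*.$$

*Proof.* Choose coordinates on $\widetilde X$ in which $Y$ has equation $\mathbf y=y_1\cdots y_r=0$. By (2.1), on sectors the norms of flat sections and their reciprocals are bounded by powers of the $|\log|y_j||$. So there is $c>0$ such that local holomorphic frames $(e_i)$ satisfy
$$|e_i|\le C|\mathbf y|^c\ \text{ for }V_!,\qquad\Big|\sum a_ie_i\Big|\ge C^{-1}|\mathbf y|^{1-c}|a|\ \text{ for }V_*.\tag{5.4}$$

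A germ of $F_k\mathcal M$ lifts to $F_k\mathcal M_!$. By (5.3), it is represented over a neighborhood of a closed ball by a cocycle in the smooth Dolbeault resolution of the logarithmic complex. By (5.4), the coefficients $u_\alpha$ of this cocycle are in $L^2(\widehat\omega)$. By (4.3), the cocycle lies in $\mathcal Z_1$. Proposition 5.1 replaces it by an element of $\mathcal Z_0$, which is a cocycle of $F_k\mathcal N$ on $B$. This gives the first inclusion.

Conversely, a germ of $F_k\mathcal M'$ is represented by an element of $\mathcal Z_0$. By Proposition 5.1, its image under $\Phi$ comes from an element of $\mathcal Z_1$. For that element, the forms $u_\alpha$ and $Du_\alpha$ are locally in $L^2(\widehat\omega)$ on $\pi^{-1}(B)$. We show that such forms lie in the Dolbeault resolution by currents of $\Omega^\bullet(\log Y)\otimes V_*$, compatibly with $D$ and $F$.

Expand such a form $u$ using a frame of $V_*$ adapted to $F$, the forms $dy_j/y_j$ and $d\bar y_j/\bar y_j$ for $j\le r$, and the forms $dy_j$ and $d\bar y_j$ for $j>r$. The volume form of $\widehat\omega$ is $|\mathbf y|^{-2}$ times Lebesgue measure, up to logarithms. So (5.4) shows that each coefficient $a$ satisfies $|\mathbf y|^{-c/2}a\in L^2$ for Lebesgue measure. By Cauchy–Schwarz, $a/\mathbf y\in L^1$. Thus $u$ defines an $L^1$ current of type $(0,\bullet)$ with values in $\Omega^\bullet(\log Y)\otimes V_*$.

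Take cutoffs $\chi_t=\prod_{j\le r}\chi(|y_j|/t)$ that vanish near $Y$ and tend to $1$ as $t\to0$. In the frame above, $d\chi_t$ has bounded coefficients tending to zero pointwise. By dominated convergence, $d\chi_t\wedge u\to0$ as a current. So the extension commutes with $D$.

Our cocycle therefore defines, by (5.3), a section of $F_k\mathcal M_*$ that extends its image under $\Phi$. Extensions are unique, so the resulting map is $\mathcal D$-linear. ∎

## 6 Proof of Main Theorem: coherence and the index formula

It remains to exclude parts of $\mathcal M'$ supported on $Z$. For this we need coherence. The argument uses the sheaf model of a commuting tuple of operators, as in [EP].

**Lemma 6.1.** *The complex $\mathcal K=\operatorname{Gr}^p_F\mathcal L$ has coherent cohomology sheaves.*

*Proof.* Let $Z_0,\dots,Z_N$ be homogeneous coordinates, with $z_i=Z_i/Z_0$. For $\zeta\in\mathbb C^N$, the sections $Z_i-\zeta_iZ_0$ define a Koszul differential on
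$$C=\Gamma\Big(\mathbb P,\mathcal K\otimes\textstyle\bigwedge^{-\bullet}\big(\mathcal O(-1)^{N}\big)\Big).$$
With the graph norms, $C$ is a fixed graded Hilbert space. Its total differential is bounded and affine in $\zeta$. By (3.5), its cohomology is finite dimensional for each $\zeta$.

Near a given $\zeta$, the invertible block of the differential remains invertible, and we may eliminate it. So the complex $\mathcal O(C)$ of $C$-valued holomorphic functions is locally homotopy equivalent to a finite complex of free $\mathcal O$-modules of finite rank. In particular it has coherent cohomology.

Setting $\zeta=z$ in Koszul degree zero defines an $\mathcal O$-linear chain map $\mathcal O(C)\to\mathcal K$. We check that it is a quasi-isomorphism at a point, which we take to be $0$. The stalk of $\mathcal O(C)$ consists of convergent power series in $\zeta$.

Consider the subcomplex of series whose coefficients all vanish on a common neighborhood of $z=0$. Given such a neighborhood, choose smooth sections $\psi_i$ of $\mathcal O(-1)$ with $\sum_{i\ge1}\psi_iZ_i=1$ outside it. Then $\psi/(1-Z_0\sum\psi_i\zeta_i)$ contracts the Koszul differential for small $\zeta$. So this subcomplex is acyclic.

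The quotient is the Koszul complex of $z-\zeta$ on power series that converge in $\mathcal K(U)$ for some neighborhood $U$ of $0$. After shrinking $U$, each such series can be uniquely re-expanded in powers of $\zeta-z$, and conversely. Hence this Koszul complex resolves the stalk $\mathcal K_0$ by the substitution $\zeta=z$. ∎

**Proposition 6.2.** *The map $\Phi$ is an isomorphism $(\mathcal M',F)\to(\mathcal M,F)$.*

*Proof.* The complex $\operatorname{Gr}^F\mathcal N$ has a finite filtration with quotients $\operatorname{Gr}_F^p\mathcal L\otimes_{\mathcal O}\operatorname{Gr}^F\mathcal D$. By Lemma 6.1 and Proposition 4.1, $\operatorname{Gr}^F\mathcal M'$ is coherent over $\operatorname{Gr}^F\mathcal D$. Thus $\mathcal M'$ is a coherent $\mathcal D$-module.

By (4.1), (4.4) and Theorem 1.1, $\operatorname{DR}(\mathcal M')\simeq\mathcal L[n]$ is the intersection complex. The characteristic variety of a coherent $\mathcal D$-module equals the microsupport of its de Rham complex; this is [KS, Theorem 11.3.3], applied to the dual complex. The microsupport of a constructible complex is Lagrangian, so $\mathcal M'$ is holonomic.

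On holonomic modules, $\operatorname{DR}$ is an exact functor to perverse sheaves and kills no nonzero module. Hence $\mathcal M'$ has no nonzero coherent submodule or quotient supported on $Z$. Both $\ker\Phi$ and $\mathcal M'/\Phi^{-1}(\mathcal M)$ are coherent and supported on $Z$, so they vanish. Proposition 5.2 and strictness now give
$$F_k\mathcal M\subset\Phi(F_k\mathcal M')\subset\mathcal M\cap F_k\mathcal M_*=F_k\mathcal M.\qquad∎$$

*Proof of Theorem 1.2.* The conditions on the $u_\alpha$ say exactly that $\sum u_\alpha\otimes\partial^\alpha$ is a cocycle of degree $n$ in $F_k\mathcal N$. Apply Proposition 6.2. ∎

*Proof of Main Theorem.* By (4.1), (4.4) and Proposition 6.2, the maps
$$\mathcal L\longleftarrow\operatorname{DR}(\tau_{\le n}\mathcal N)\longrightarrow\operatorname{DR}(\mathcal M)[-n]=\mathcal I$$
are filtered quasi-isomorphisms. On graded pieces they are $\mathcal O$-linear, and all terms are annihilated by the ideal of $X$. We may therefore tensor with $E$, and (3.5) gives the statement about kernels. It follows that
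$$\operatorname{Ind}(\eth_E^p)=\chi(X,\operatorname{Gr}_F^p\mathcal I\otimes E)=\int_X\operatorname{ch}(E)\cap\operatorname{td}_*[\operatorname{Gr}_F^p\mathcal I],$$
by GAGA and the Riemann–Roch theorem of [BFM]. Summing over $p$ gives (1.1). ∎

*Proof of Corollary 1.3.* Harmonic projection commutes with $\Pi^p$. By the Main Theorem, Saito's $F^pIH^q(X,V)$ is therefore the space of harmonic $q$-forms of level at least $p$.

An isomorphism of intersection complexes is determined by its restriction to $M$, so our identification commutes with complex conjugation. If $V$ has weight $w$, conjugation exchanges levels $p$ and $q+w-p$. Thus $F^p\cap\overline{F^{q+w-p}}$ consists of the harmonic forms of level exactly $p$. ∎

**Remark 6.3.** For $V=\mathbb C$, formula (1.1) can be written in the shape familiar from conic and edge spaces:
$$\sum_p(-y)^p\operatorname{Ind}(\eth^p_E)=\int_{X_{\rm reg}}\operatorname{ch}(E)\operatorname{ch}(\Lambda_yT^*)\operatorname{td}(T)+\int_{\operatorname{Sing}X}\operatorname{ch}(E)\cap\sigma_y.$$
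The first term is the Chern–Weil integral of the incomplete metric, and $\sigma_y\in H_*(\operatorname{Sing}X;\mathbb Q)[y]$ does not depend on $E$. Indeed, the tangent bundle $T$ extends with a smooth metric to a resolution dominating the Nash blow-up. So the first term is the pairing of $\operatorname{ch}(E)$ with a homology class that agrees with $IT_y(X,\mathbb C)$ over $X_{\rm reg}$.

## A Appendix

We prove Claim 3.1 by an averaged form of the method of regular projections in [Mos]. Let $f$ have degree $d$ and top homogeneous part $f_d$. Fix $z$ with $f(z)\ne0$.

For almost every $v\in\mathbb C^N$, the line $z+\mathbb Cv$ meets $\{f=0\}$ transversally in $d$ points $a_j=z+\lambda_j(z,v)v$, and
$$f(z)=f_d(v)\prod_j(-\lambda_j).$$
Differentiating $f(z+\lambda_jv)=0$ gives
$$\partial_z\lambda_j=-\frac{df_{a_j}}{df_{a_j}(v)}=\partial_v\log\lambda_j.$$
Since $df_{a_j}(\xi(a_j))=0$,
$$\left|\frac{df_z(\xi(z))}{f(z)}\right|=\left|\sum_j\frac{\partial_z\lambda_j\big(\xi(z)-\xi(a_j)\big)}{\lambda_j}\right|\le\operatorname{Lip}(\xi)\,|v|\sum_j|\partial_v\log\lambda_j|.$$
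It suffices to bound the integral of the last sum over the unit cube in $v$, uniformly in $z$. By the Cauchy–Riemann equations we may replace $|\partial_v\log\lambda_j|$ by $|\nabla_v\arg\lambda_j|$.

Consider a generic real line $v(t)$ parallel to a coordinate axis. By the area formula, $\sum_j\int|\frac d{dt}\arg\lambda_j|\,dt$ is the integral over $\theta\in[0,2\pi)$ of the number of transverse solutions of $\arg\lambda_j(t)=\theta$. Each such solution gives an isolated real solution $(t,r)$ of
$$f\big(z+re^{i\theta}v(t)\big)=0.$$
This is a pair of real polynomial equations of degree at most $2d$, so the number of isolated solutions is bounded in terms of $d$. Fubini's theorem completes the proof. ∎
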